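\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\G}{\mathbf G}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}

\title[A short proof of arithmetic QUE for division algebras]
{A short proof of arithmetic quantum unique ergodicity for division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Silberman and Venkatesh proved quantum unique ergodicity for non-degenerate
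sequences of Hecke--Maass forms attached to a division algebra of prime
degree over $\Q$. Their proof combines the microlocal lift and the
Einsiedler--Katok theorem with a bound for the mass of Hecke eigenfunctions in
thin tubes. We derive that bound from Dirichlet's approximation theorem, a
count of eigenlines modulo $p$, and the Cauchy--Schwarz inequality. The proof
needs no amplifier, covering lemma or $p$-adic harmonic analysis. It also
does not need the degree to be prime.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statements}
Let $D$ be a central division algebra over $\Q$ of degree $d\ge2$, with a fixed
identification $D\otimes\R=M_d(\R)$. Let $\G$ be the algebraic group
$D^\times$ modulo its centre, so that $G=\G(\R)=\PGL_d(\R)$. Let $A<G$ be the
positive diagonal subgroup. For a compact open subgroup $K_f<\G(\Af)$ put
\[
X=\G(\Q)\backslash\G(\mathbb A)/K_f,\qquad Y=X/\mathrm{PO}_d(\R).
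\]
These spaces are compact and carry natural probability measures $dx$ and $dy$.
The space $X$ is a finite union of $G$-orbits. The class number one hypothesis
of \cite{SV2} says that there is just one orbit, so that
$X=\Gamma\backslash G$ with $\Gamma=\G(\Q)\cap K_f$. For odd $d$ this is the
same as saying that $X$ is connected. When $K_f$ is the image of the adelic
units of an order, $\Gamma$ is the image of the unit group of that order.

Fix a sufficiently large number $p_0$. By a \emph{Hecke eigenfunction} we mean
a unit vector $\psi\in L^2(X)$ which, for every prime $p>p_0$, is an
eigenfunction of the standard Hecke operator $T_p$ recalled in
\S\ref{sec:setup}. Every normalized joint eigenfunction of the Hecke algebra
is one. We write $\mu_\psi=|\psi|^2dx$.

A \emph{Maass form} is a joint eigenfunction on $Y$ of the invariant
differential operators. A sequence of Maass forms is \emph{non-degenerate}
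\cite[\S3.3]{SV1} if its spectral parameters $\nu_n$ tend to infinity and every
limit point of $\nu_n/\|\nu_n\|$ is regular.

\begin{theorem}\label{thm:que}
Assume one of the following:
\begin{enumerate}
\item[(a)] $d$ is prime and $X$ is a single $G$-orbit;
\item[(b)] $d\ge3$ is arbitrary and $X$ is connected.
\end{enumerate}
Let $\psi_n$ be a non-degenerate sequence of Maass forms on $Y$ which are
Hecke eigenfunctions. Then $|\psi_n|^2dy\to dy$ weakly, and the microlocal
lifts of the $\psi_n$ converge to $dx$.
\end{theorem}

Case (a) is the main theorem of Silberman and Venkatesh
\cite[Theorems 1.1 and 6.5]{SV2}. The work in their paper lies in a bound for
the mass of tubes, which we prove in the following form. Throughout,
$\|\cdot\|$ on matrices is the operator norm.

\begin{theorem}\label{thm:tube}
Let $d\ge2$ be arbitrary. Let $H\in M_d(\R)$ be non-scalar, let
$\Omega\subset G$ be open and relatively compact, and put
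\[
B_\eps=\{b\in\Omega:\ \|b^{-1}Hb-H\|<\eps\},\qquad \delta=\frac1{5(d^2+1)}.
\]
Then $\mu_\psi(xB_\eps)\ll\eps^{\delta}$, uniformly in $x\in X$, in $\eps>0$ and
in the Hecke eigenfunction $\psi$.
\end{theorem}

The set $B_\eps$ is a tube around a bounded piece of the centralizer of $H$.
Taking $d$ prime and $H$ to represent an element $a\ne1$ of $A$ recovers
\cite[Theorem 5.3(2)]{SV2}.

\subsection{Previous work}
Rudnick and Sarnak \cite{RS} introduced the idea of dispersing mass by Hecke
correspondences. For $d=2$ the tube bound is due to Bourgain and Lindenstrauss
\cite{BoL}, and Theorem~\ref{thm:que} is due to Lindenstrauss \cite{L}.

For odd prime $d$ I know of three proofs. The first, in Silberman's thesis
\cite{Si}, selects disjoint Hecke translates of a tube using the geometry of
buildings. The second \cite{SV2}, which its authors describe as more
streamlined, combines a covering argument with a higher rank amplifier.
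The third, by Shem-Tov \cite{Sh}, extends the method of Brooks and
Lindenstrauss \cite{BrL}. It treats maximal orders and needs Hecke operators at
only one prime, but it relies on the Satake isomorphism and on Macdonald's
formulas. For composite $d$ I know only the partial results of Anantharaman and
Silberman \cite{AS}, which use no Hecke operators and do not exclude components
of zero entropy.

\subsection{What is new}
We attach to each $x\in X$ a lattice $\Lambda_x\subset M_d(\R)$, conjugate to
an order of $D$. By Dirichlet's theorem, some $\theta\in\Lambda_x$ is very close
to a multiple of $H$. The tube $xB_\eps$ then lies in the set $E$ of points
whose lattice contains a nearby conjugate of $\theta$. At a $p$-Hecke neighbour
outside $E$, this conjugate has a denominator which is a nontrivial power of
$p$. Hence \emph{such neighbours form disjoint sets for different primes}. The
equation $T_p\psi=\lambda\psi$ and its adjoint show that each of these sets
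carries at least a constant times the mass of $E$. So $E$ has small mass.

This removes the three technical components of \cite{SV2}.
\begin{itemize}
\item The Diophantine analysis of all returning rational elements
(Lemmas 4.8, 4.9 and Proposition 4.10 there) is replaced by one application of
Dirichlet's theorem.
\item The covering argument and the count of intersections in tori
(\S3 and Lemma 5.1 there) are replaced by the disjointness above and the
elementary Lemma~\ref{lem:local}.
\item The amplifier (Appendix A there), built from the $p$-adic Plancherel and
Paley--Wiener theorems, is not needed.
\end{itemize}
We never classify the subalgebras of $D$, so primality plays no role. To my
knowledge Theorem~\ref{thm:que} is new for composite $d$.

Some ideas are borrowed. Separating large from small eigenvalues, and using
neighbours at distance one or two accordingly, follows \cite{BoL}.
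Discarding the primes that divide a discriminant is as in \cite{SV2}.
Inequality \eqref{eq:s} below plays the role of the smallness conditions on
subgroups in \cite{Ma,ShS}. We do not reprove the additional results of
\cite{SV2} for other groups (Theorems 5.3(1) and 6.6 there).

\subsection{Quoted results}
We use no result of \cite{SV2}. Apart from textbook facts, we quote only what
that paper also takes from earlier work: Lindenstrauss's theorem for the case
$d=2$ of Theorem~\ref{thm:que}, the microlocal lift, and measure rigidity.
In the next two statements $X$ is connected, so it is a compact quotient of
$\SL_d(\R)$ by a lattice.

\begin{quoted}[Microlocal lift {\cite[Theorem 1.6]{SV1}}]\label{thm:lift}
Let $\psi_n$ be a non-degenerate sequence of normalized Maass forms. Their
microlocal lifts $\omega_n$ are distributions on $X$ which project to
$|\psi_n|^2dy$. After passing to a subsequence, there are
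$\tilde\psi_n\in L^2(X)$ such that:
\begin{enumerate}
\item[(i)] $\int\phi\,|\tilde\psi_n|^2dx-\omega_n(\phi)\to0$ for all
$\phi\in C^\infty(X)$;
\item[(ii)] every weak limit of $|\tilde\psi_n|^2dx$ is $A$-invariant.
\end{enumerate}
If the $\psi_n$ are eigenfunctions of an algebra of bounded operators on
$C^\infty(X)$ commuting with $G$, the $\tilde\psi_n$ may be chosen to be
eigenfunctions of it too.
\end{quoted}

\begin{quoted}[Einsiedler--Katok]\label{thm:EK}
Let $d\ge3$, and let $\sigma$ be an $A$-invariant ergodic probability measure on
$X$. Write $h_\sigma(a)$ for the entropy of $a\in A$.
\begin{enumerate}
\item[(i)] There are constants $c_{ij}\ge0$ such that
$h_\sigma(\diag(e^{t_1},\dots,e^{t_d}))=\sum_{i,j}c_{ij}\max(t_i-t_j,0)$.
\item[(ii)] If $h_\sigma(a)>0$ for every $a\in A\setminus\{1\}$, then
$\sigma=dx$.
\end{enumerate}
\end{quoted}

Part (ii) is \cite[Theorem 4.1]{EK}. For the entropy formula (i), see \cite{EK}
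or \cite[Proposition 3.1]{EKL}.

\section{Orders and Hecke neighbours}\label{sec:setup}

Write points of $X$ as $[g,h]$, with $g\in\mathrm{GL}_d(\R)$ and
$h\in(D\otimes\Af)^\times$. The group $G$ acts by $[g,h]b=[gb,h]$. Fix an order
of $D$ whose closure $\Oh=\prod_p\mathcal O_p$ is normalized by $K_f$. To get
one, intersect the finitely many $K_f$-conjugates of any order. We take
$p_0\ge4d^2$ so large that, for $p>p_0$, we can identify $\mathcal O_p$ with
$M_d(\Z_p)$, and $K_f$ is the product of $\PGL_d(\Z_p)$ and a subgroup supported
away from $p$.

For $x=[g,h]$ put
\[
\Lambda_x=g^{-1}\bigl(D\cap h\Oh h^{-1}\bigr)g\subset M_d(\R).
\]
This lattice depends only on $x$. It is conjugate to an order of $D$, and
$\Lambda_{xb}=b^{-1}\Lambda_xb$ for $b\in G$. We use that $D$ is a division
algebra through the following facts.
\begin{enumerate}
\item[(D1)] Every $\Lambda_x$ has a $\Z$-basis of norm $O(1)$, uniformly in $x$,
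because $X$ is compact.
\item[(D2)] A nonzero $\theta\in\Lambda_x$ has $\|\theta\|\ge1$, because
$\det\theta$ is a nonzero integer.
\item[(D3)] A non-scalar $\theta\in\Lambda_x$ generates a field over $\Q$. So its
minimal polynomial $f$ is monic, integral and irreducible of degree at least
$2$, and its characteristic polynomial is $f^m$ with $m\le d/2$.
\end{enumerate}

Now fix a prime $p>p_0$. For $\Z_p$-lattices in $\Q_p^d$, write $M\prec L$ if
$M$ is a sublattice of index $p$ in $L$. A \emph{step} is a move from $L$ to $M$
or from $M$ to $L$. Each lattice has
\[
N=1+p+\dots+p^{d-1}
\]
lattices one step below it, and $N$ one step above it.

Given $x=[g,h]$ and a lattice $L$, let $x_L=[g,h']$, where $h'$ agrees with $h$
away from $p$ and $h'_p\Z_p^d=L$. Thus $x=x_{L_0}$ for $L_0=h_p\Z_p^d$. The Hecke
operator $T=T_p$ and its adjoint on $L^2(X)$ are given by
\[
T\phi(x_L)=\sum_{M\prec L}\phi(x_M),\qquad
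T^*\phi(x_M)=\sum_{L\succ M}\phi(x_L).
\]
They commute with $G$. They also commute with each other: for $M\ne M'$, a path
$M\prec L\succ M'$ must have $L=M+M'$, a path $M\succ I\prec M'$ must have
$I=M\cap M'$, and one exists exactly when the other does. Hence
$T\psi=\lambda\psi$ implies $T^*\psi=\bar\lambda\psi$.

An element $\theta\in\Lambda_x$ acts on $\Q_p^d$ through
$g\theta g^{-1}\in D\subset M_d(\Q_p)$, with the same characteristic
polynomial. The ring $h'_pM_d(\Z_p)h_p'^{-1}$ is the endomorphism ring of $L$,
and the conditions at the other primes do not change. Therefore
\begin{equation}\label{eq:stable}
\theta\in\Lambda_{x_L}\iff\theta L\subset L\qquad(\theta\in\Lambda_x).
\end{equation}
If $M\prec L$ and $\theta$ preserves one of $M$ and $L$, then $p\theta$
preserves the other, since $pL\subset M\subset L$. By induction,
\begin{equation}\label{eq:steps}
p^j\Lambda_x\subset\Lambda_{x_L}\quad\text{if $L$ is within $j$ steps of $L_0$.}
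\end{equation}

\section{Counting stable lattices}

Put $s=dp^{d/2-1}$, and note that
\begin{equation}\label{eq:s}
(p+1)s^2=d^2(p^{d-1}+p^{d-2})\le d^2N.
\end{equation}

\begin{lemma}\label{lem:local}
Let $\theta\in M_d(\Q_p)$ have an integral characteristic polynomial whose
reduction modulo $p$ has no root of multiplicity greater than $d/2$. Call a
lattice $L$ \emph{stable} if $\theta L\subset L$.
\begin{enumerate}
\item[(a)] A stable lattice has at most $s$ stable lattices one step above it,
and at most $s$ one step below it.
\item[(b)] An unstable lattice has at most one stable lattice one step above it,
and at most one stable lattice one step below it.
\item[(c)] Let $M\prec L$, with $L$ stable and $M$ unstable. There are at most
$(d^2+3)N$ pairs $(I,M')$ such that $M\succ I\prec M'\prec L'$ for some stable
$L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a stable lattice $L$, these lattices correspond to the eigenlines of
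$\theta$ in $p^{-1}L/L$ and in the dual of $L/pL$, respectively. An eigenspace
has dimension $r\le d/2$, so it contains $1+p+\dots+p^{r-1}\le rp^{d/2-1}$
lines. The dimensions of the eigenspaces add up to at most $d$.

(b) Otherwise the lattice would be the intersection or the sum of two stable
lattices, and so would be stable.

(c) For each pair choose such an $L'$, and put $J=L\cap L'$. Then $J$ is stable,
$I\subset J\subset L$, and $[L:I]=[L':I]=p^2$. There are three cases.

If $J=L$, then $L'=L$ and $M'\prec L$. Either $M'=M$, or $M'$ determines
$I=M\cap M'$. This gives at most $2N$ pairs.

If $J=I$, then $I$ is stable, so it is unique by (b). This gives at most $N$
pairs.

Otherwise $I\prec J\prec L$ and $J\prec L'$. By (a) there are at most $s^2$
choices of $(J,L')$. Since $M$ is unstable we have $J\ne M$, so $I=J\cap M$. The
group $L'/I$ has order $p^2$, so there are at most $p+1$ choices of $M'$. By
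\eqref{eq:s} this gives at most $d^2N$ pairs.
\end{proof}

\section{The main estimate}

\begin{proposition}\label{prop:main}
Let $x_0\in X$, let $\theta_0\in\Lambda_{x_0}$ be non-scalar with minimal
polynomial $f$, and let $Q\ge1$. Let $\Theta$ be the set of $\theta\in M_d(\R)$
which have the same characteristic polynomial as $\theta_0$ and satisfy
$\|\theta-\theta_0\|\le\frac13Q^{-4}$. Put
\[
E=\{x\in X:\ \Lambda_x\cap\Theta\ne\emptyset\}.
\]
Let $\mathcal P$ be the set of primes $p$ with $p_0<p\le Q$ and
$p\nmid\disc f$. Then every Hecke eigenfunction $\psi$ satisfies
$|\mathcal P|\,\mu_\psi(E)\le9d^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: disjoint sets.}
For $\theta,\theta'\in\Theta$, $x\in X$ and positive integers $n,n'$ with
$nn'\le Q^4$, we have
\begin{equation}\label{eq:unique}
n\theta\in\Lambda_x\ \text{ and }\ n'\theta'\in\Lambda_x
\quad\Longrightarrow\quad\theta=\theta'.
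\end{equation}
Indeed, $nn'(\theta-\theta')$ lies in $\Lambda_x$ and has norm at most $2/3$, so
it vanishes by (D2). For $p\in\mathcal P$ put
\[
W_p=\{x\in X\setminus E:\ p^2\theta\in\Lambda_x\text{ for some }\theta\in\Theta\}.
\]
Since $\Theta$ is compact, $E$ is closed and each $W_p$ is Borel. The sets $W_p$
are pairwise disjoint. For if $x\in W_p\cap W_q$ with $p\ne q$, then
\eqref{eq:unique} gives a single $\theta\in\Theta$ with
$p^2\theta,q^2\theta\in\Lambda_x$. Then $\theta\in\Lambda_x$, contrary to
$x\notin E$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\mu_\psi(E)\le9d^2\mu_\psi(W_p)\qquad(p\in\mathcal P).
\end{equation}

\emph{Step 2: the neighbours of $E$.}
Fix $p\in\mathcal P$, and write $W=W_p$ and $T=T_p$. Put
\[
F=\{y\in X\setminus E:\ T^*1_E(y)>0\}.
\]
Let $x=x_{L_0}\in E$ and $\theta\in\Lambda_x\cap\Theta$. Lemma~\ref{lem:local}
applies to $\theta$, by (D3) and because $p\nmid\disc f$. If $L$ is within four
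steps of $L_0$, then $p^4\theta\in\Lambda_{x_L}$ by \eqref{eq:steps}. So by
\eqref{eq:unique}, no element of $\Theta$ other than $\theta$ can lie in
$\Lambda_{x_L}$. With \eqref{eq:stable} this gives
\begin{equation}\label{eq:dict}
x_L\in E\iff L\text{ is stable}\qquad(L\text{ within four steps of }L_0).
\end{equation}
Also, by \eqref{eq:steps},
\begin{equation}\label{eq:two}
x_L\in E\cup W\qquad(L\text{ within two steps of }L_0).
\end{equation}
Thus $F$ consists exactly of the points $x_M$ with $x\in E$ and $M\prec L_0$
unstable, and $F\subset W$. By \eqref{eq:dict}, Lemma~\ref{lem:local} gives
\begin{align}
T1_E\le s,\quad T^*1_E\le s,\quad N-s\le T1_F\le N&\qquad\text{on }E,
\label{eq:onE}\\
T^*1_E=1,\quad TT^*1_F\le(d^2+3)N&\qquad\text{on }F.\label{eq:onF}
\end{align}
Here \eqref{eq:onE} comes from part (a), and $T^*1_E=1$ from part (b). For the
last bound, $TT^*1_F(x_M)$ counts the paths $M\succ I\prec M'$ with
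$x_{M'}\in F$. For each such path, the definition of $F$ gives $L'\succ M'$ with
$x_{L'}\in E$. This $L'$ is within four steps of $L_0$, so it is stable, and
part (c) applies.

\emph{Step 3: Cauchy--Schwarz.}
Write $P_U$ for multiplication by $1_U$ on $L^2(X)$. Let $S$ be $T$ or $TT^*$.
If $S1_V\le\alpha$ on $U$ and $S^*1_U\le\beta$ on $V$, then
$\|P_USP_V\|\le\sqrt{\alpha\beta}$. This is Schur's test: by Cauchy--Schwarz,
\[
\int_U|S(1_V\phi)|^2\le\alpha\int_US(1_V|\phi|^2)
=\alpha\int_V|\phi|^2\,S^*1_U\le\alpha\beta\|\phi\|^2.
\]
From \eqref{eq:onE}, \eqref{eq:onF} and $T^*T=TT^*$ we obtain
\[
\|P_ETP_E\|\le s,\qquad\|P_ETP_F\|\le\sqrt N,\qquad
\|P_FT^*\|^2=\|P_FTT^*P_F\|\le(d^2+3)N.
\]
Put $u=\|P_E\psi\|$ and $w=\|P_W\psi\|$, so that $\|P_F\psi\|\le w$. At a point
of $F$, exactly one term of the sum defining $T^*$ comes from $E$. Hence
\[
\|P_FT^*P_E\psi\|^2=\int_FT^*(1_E|\psi|^2)=\int_E|\psi|^2\,T1_F\ge(N-s)u^2.
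\]

Now restrict the equation $T\psi=\lambda\psi$ to $E$, and the equation
$T^*\psi=\bar\lambda\psi$ to $F$. By the description of $F$ and by
\eqref{eq:two},
\[
\lambda P_E\psi=P_ETP_E\psi+P_ETP_F\psi,\qquad
P_FT^*P_E\psi=\bar\lambda P_F\psi-P_FT^*P_W\psi.
\]
Taking norms gives
\[
|\lambda|\,u\le su+\sqrt N\,w,\qquad
\sqrt{N-s}\;u\le\bigl(|\lambda|+\sqrt{(d^2+3)N}\bigr)w.
\]
Since $p>4d^2$, \eqref{eq:s} gives $s\le\frac12\sqrt N\le\frac12N$. If
$|\lambda|\ge\sqrt N$, the first inequality yields $u\le2w$. If
$|\lambda|<\sqrt N$, the second yields
$u\le\sqrt2\,(1+\sqrt{d^2+3})\,w\le3dw$. In both cases \eqref{eq:goal} holds.
\end{proof}

\section{Proof of Theorem \ref{thm:tube}}

We may assume that $\eps$ is small. Put $R=\lfloor\eps^{-1/(d^2+1)}\rfloor$.
Express $H$ in a basis of $\Lambda_x$ as in (D1), and apply Dirichlet's
simultaneous approximation theorem to its $d^2$ coordinates. We get an integer
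$t$ and an element $\theta_0\in\Lambda_x$ with
\[
1\le t\le R^{d^2},\qquad\|\theta_0-tH\|\ll1/R.
\]
The distance from $tH$ to the scalar matrices is at least that from $H$, so
$\theta_0$ is non-scalar once $\eps$ is small. For $b\in B_\eps$ we have
\[
\|b^{-1}\theta_0b-\theta_0\|\le t\eps+O(1/R)\le C/R,
\]
with $C$ independent of $x$ and $\eps$. Apply Proposition~\ref{prop:main} with
$x_0=x$ and $Q=(R/(3C))^{1/4}$. For $b\in B_\eps$ the matrix $b^{-1}\theta_0b$
lies in $\Lambda_{xb}\cap\Theta$. Hence $xB_\eps\subset E$.

The roots of $f$ have absolute value at most $\|\theta_0\|\ll R^{d^2}$. So
$\disc f$ is a nonzero integer of size $R^{O(1)}$, and it has $O(\log R)$ prime
factors. By Chebyshev's bound there are $\gg Q/\log Q$ primes up to $Q$.
Therefore $|\mathcal P|\gg R^{1/5}$, and
\[
\mu_\psi(xB_\eps)\le\mu_\psi(E)\ll R^{-1/5}\ll\eps^\delta.
\]
This proves Theorem~\ref{thm:tube}.\qed

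\section{Proof of Theorem \ref{thm:que}}

The passage from tube bounds to entropy is standard. We include a proof.

\begin{lemma}\label{lem:entropy}
Let $\mu$ be an $A$-invariant weak limit of measures $\mu_\psi$ of Hecke
eigenfunctions. Let $H$ be a non-scalar diagonal matrix with entries in
$\{0,1\}$, and let $a=e^H\in A$. Then $h_\sigma(a)>0$ for almost every
$A$-ergodic component $\sigma$ of $\mu$.
\end{lemma}

\begin{proof}
Since $X$ is compact, there is a relatively compact open neighbourhood $\Omega$
of $1\in G$ such that $b\mapsto xb$ is injective on $\Omega\cup a^{-1}\Omega a$
for every $x\in X$. The sets $xB_\eps$ are open, so Theorem~\ref{thm:tube} passes
to the limit and gives $\mu(xB_\eps)\ll\eps^\delta$.

Choose a finite Borel partition $\xi$ of $X$ such that $y\in x\Omega$ whenever
$x$ and $y$ lie in the same atom. Put $\xi_n=\bigvee_{|j|\le n}\xi a^j$, and let
$x,y$ lie in the same atom of $\xi_n$. Then $ya^j=xa^jb_j$ with $b_j\in\Omega$,
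for $|j|\le n$. Injectivity gives $b_{j+1}=a^{-1}b_ja$. So $b=b_0$ satisfies
$a^{n}ba^{-n},\,a^{-n}ba^{n}\in\Omega$.

Represent the elements of $\Omega$ by matrices of determinant $\pm1$. These
matrices and their inverses are bounded. Conjugation by $a^{\pm n}$ multiplies
the $(i,k)$ entry by $e^{\pm n(H_{ii}-H_{kk})}$. So the $(i,k)$ entry of $b$ is
$O(e^{-n})$ whenever $H_{ii}\ne H_{kk}$. Hence $\|Hb-bH\|\ll e^{-n}$, and
$y\in xB_\eps$ with $\eps=O(e^{-n})$. Thus every atom of $\xi_n$ has
$\mu$-measure $O(e^{-\delta n})$.

Let $\mu'$ be any $a$-invariant probability measure bounded by a constant
multiple of $\mu$. The Shannon entropy of $\xi_n$ with respect to $\mu'$ is then
at least $\delta n-O(1)$. Dividing by $2n+1$ gives $h_{\mu'}(a)\ge\delta/2$.

Suppose that the components with $h_\sigma(a)=0$ had positive total weight.
Their normalized average would be such a measure $\mu'$. But the entropy of an
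average of invariant measures is the average of their entropies (Jacobs'
theorem; see \cite[Theorem 8.4]{W}). So $h_{\mu'}(a)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:que}]
As in \cite{SV2}, the case $d=2$ is Lindenstrauss's theorem \cite{L}. For odd
$d$, case (a) is contained in case (b). So let $d\ge3$ and let $X$ be connected.
It suffices to show that every subsequence of $(\psi_n)$ has a further
subsequence along which the conclusion holds.

Apply Theorem~\ref{thm:lift} to the algebra generated by the $T_p$, $p>p_0$.
Taking $\phi=1$ in (i) shows that $\|\tilde\psi_n\|\to1$. So after rescaling, the
$\tilde\psi_n$ are Hecke eigenfunctions. Since $X$ is compact, we may assume
that $\mu_{\tilde\psi_n}$ converges to a probability measure $\mu$, which is
$A$-invariant by (ii).

There are finitely many matrices $H$ as in Lemma~\ref{lem:entropy}. So almost
every $A$-ergodic component $\sigma$ of $\mu$ has $h_\sigma(e^H)>0$ for all of
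them. Fix such a $\sigma$, and let $a=\diag(e^{t_1},\dots,e^{t_d})$ be a
nontrivial element of $A$. Take $H_{ii}=1$ when $t_i$ is maximal, and $H_{ii}=0$
otherwise. By Theorem~\ref{thm:EK}(i), $c_{ij}>0$ for some $i,j$ with
$H_{ii}>H_{jj}$. For this pair $t_i>t_j$, so $h_\sigma(a)>0$. By
Theorem~\ref{thm:EK}(ii), $\sigma=dx$.

Hence $\mu=dx$, and Theorem~\ref{thm:lift}(i) gives $\omega_n\to dx$. Projecting
to $Y$ gives $\int\phi\,|\psi_n|^2dy\to\int\phi\,dy$ for smooth $\phi$. By
uniform approximation the same holds for every $\phi\in C(Y)$.
\end{proof}

\end{document}
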